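\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\CC}{\mathcal C}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A semi-axis of purely absolutely continuous spectrum]{Purely Absolutely Continuous Spectrum and the Bethe--Sommerfeld Property of Multi-dimensional Quasi-periodic Schr\"odinger Operators with Diophantine Frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study operators $-\Delta+V$ in $\R^d$, $d\ge2$, with analytic quasi-periodic potentials whose frequencies satisfy an explicit Diophantine condition independent of $V$. For every phase, the spectrum contains a semi-axis and is purely absolutely continuous there. For small $V$, the whole spectrum is purely absolutely continuous. The condition has full measure if $d=2$, if $d=3$ and there are at most $22$ basic frequencies, and in any dimension if there are $d+1$ of them. The proof combines multi-scale analysis with the determinant method and a scissors congruence invariant of the Fermi surface.
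\end{abstract}

\maketitle

\section{Introduction}

Fix integers $l>d\ge2$ and vectors $\omega_1,\dots,\omega_l\in\R^d$, the basic frequencies. For $n\in\Z^l$ put $n\omega:=\sum_jn_j\omega_j$ and $|n|:=\max_j|n_j|$. This paper concerns the operators
\begin{equation}
H_\theta:=-\Delta+\sum_{n\in\Z^l}V_ne^{i\langle n,\theta\rangle}e^{i\langle n\omega,x\rangle},\qquad\theta\in\mathbb T^l,
\end{equation}
in $L^2(\R^d)$. The potential is real and analytic: $V_{-n}=\bar V_n$, and for some $\alpha\in(0,1]$
\begin{equation}
\|V\|_\alpha:=\sum_n|V_n|e^{\alpha|n|}<\infty .
\end{equation}
We impose the Strong Diophantine Condition of Karpeshina, Parnovski and Shterenberg \cite{KPS}: for some $B_0,\mu>0$ and all linearly independent $n_1,\dots,n_d\in\Z^l$,
\begin{equation}\label{SDC}
|\det(n_1\omega,\dots,n_d\omega)|\ge B_0\max_i|n_i|^{-\mu}.
\end{equation}
It implies the usual Diophantine condition with some exponent $\tau>0$. We require this exponent not to be too large:
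\begin{equation}\label{DC}
\|n\omega\|\ge B_1|n|^{-\tau}\quad(n\ne0),\qquad\Bigl(d-4+\frac2{\sqrt3}\Bigr)\tau<1 .
\end{equation}
For $d=2$ this adds nothing to \eqref{SDC}. Here are our results.

\begin{thm}\label{main}
Assume \eqref{SDC} and \eqref{DC}. There is $\lambda_*$, depending only on $\omega$, $\alpha$ and an upper bound for $\|V\|_\alpha$, such that for every $\theta$ the spectrum of $H_\theta$ contains $[\lambda_*,+\infty)$ and is purely absolutely continuous on this semi-axis.
\end{thm}

\begin{thm}\label{small}
Assume \eqref{SDC} and \eqref{DC}. There is $\varepsilon_*=\varepsilon_*(\omega,\alpha)>0$ such that if $\|V\|_\alpha\le\varepsilon_*$, then for every $\theta$ the whole spectrum of $H_\theta$ is purely absolutely continuous.
\end{thm}

Almost every $\omega$ satisfies \eqref{SDC}, see \cite{KPS}, and is Diophantine with every exponent $\tau>(l-d)/d$. So is every algebraic $\omega$ whose $d\times d$ minors are rationally independent, by Liouville's inequality and the subspace theorem \cite{Sch}. Both theorems apply to all these frequencies in the following cases:
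\[
d=2;\qquad d=3,\ l\le22;\qquad d=4,5,\ l\le7;\qquad\text{any }d,\ l=d+1 .
\]

In dimension one, absolutely continuous spectrum at high energies was found by Dinaburg and Sinai \cite{DS}. Eliasson \cite{E} proved that it is pure, for all Diophantine frequencies and all phases, and that generically it has a dense set of gaps. For periodic potentials the spectrum is purely absolutely continuous \cite{Th}, and for $d\ge2$ it contains a semi-axis \cite{P}; this is the Bethe--Sommerfeld property. It can fail for general almost periodic potentials \cite{DFG}.

For quasi-periodic potentials in $d\ge2$, the closest results are \cite{KS}, for a special planar family of frequencies, and \cite{KPS}. The latter treats trigonometric polynomials, for all $d$ and $l$. It shows that the absolutely continuous spectrum contains a semi-axis for a set of frequencies of full measure. This set depends on $V$ and results from infinitely many excisions, so it gives no way to decide whether a given $\omega$ belongs to it. Singular spectrum is not excluded there, and purity is posed as an open problem. Shi \cite{Shi} rules out eigenvalues in bounded energy intervals, at small coupling and for most frequencies.

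The corresponding lattice results with several phase variables \cite{BGS,B,JLS} also discard frequencies during the proof. Prescribed Diophantine frequencies are handled in \cite{CSZ}, with one phase variable. In the ranges listed above, Theorem \ref{main} answers the question of \cite{KPS} on purity and makes the set of frequencies explicit. It is a multi-dimensional counterpart of Eliasson's theorem.

As in \cite{KPS}, we work in momentum space, with operators on $\ell^2(\Z^l)$ depending on a quasi-momentum $k\in\R^d$. We construct no Bloch waves. The proof has three parts.

The first is a resolvent estimate for most $k$ on every line. Its scheme comes from Bourgain, Goldstein and Schlag \cite{BGS}, and the use of estimates on lines from Bourgain \cite{B}. The scheme needs a cube of size $R$ to contain at most $R^{1-\sigma}$ resonant sites. Discrepancy estimates such as \cite{LPT} give such bounds for one-dimensional orbits; on higher-dimensional lattices they are usually obtained by discarding frequencies. We obtain the bound from the determinant method of Bombieri, Pila and Wilkie \cite{BP,PW}. Together with \eqref{SDC}, it places the resonant sites on few varieties of dimension less than $d$. We then count integer points on these varieties using \cite{Sal,V}.

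The second part deduces absolute continuity. The Borel transform of a spectral measure at height $\epsilon$ is determined by matrices of size $|\log\epsilon|^C$. Their eigenvalues are algebraic in $k$, and the nearly critical values contribute little. A related Sard-type argument for the density of states appears in \cite{GS}.

The third part excludes gaps. Resonances cut the Fermi surface into pieces, translate them, and may cancel one piece against another. Dubins, Hirsch and Karush \cite{DHK} showed that a disc cannot be cut with scissors into a square, because the length of convex arcs minus the length of concave arcs is invariant. We define a similar quantity from the jumps of the momentum distribution and show that it hardly changes from one scale to the next. It is large for a sphere and zero in a gap.

Section \ref{s2} fixes notation, and Section \ref{s3} proves the counting bound. Sections \ref{s4} and \ref{s5} contain the initial step and the induction. The theorems are proved in Sections \ref{s6} and \ref{s7}. Auxiliary facts are collected in the Appendices.

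We do not cover all $d$ and $l$, so the theorem of \cite{KPS} is not contained in ours. The bound on $\tau$ is used only in Proposition \ref{count}. For $d=3$ it comes from the best known estimate for integer points on cubic surfaces, and the expected estimate would remove it. For $d\ge4$ and large $l$ that proposition fails, because ellipsoids can contain too many lattice points. We do not know whether Theorem \ref{main} holds under \eqref{SDC} alone.

\section{Notation and general conventions}\label{s2}

Fix $K_0\ge\max(1,\|V\|_\alpha)$ and put $K_1:=2K_0+1$. The constants $C,c>0$ may depend on $\omega,\alpha,K_0$ and may change from line to line. All scales are assumed large in terms of these data. Points of $\Z^l$ are called sites. We put $\Omega(R):=\{n:|n|\le R\}$ and write $\be_n$ for the standard basis of $\ell^2(\Z^l)$.

For $E\in\R$ and $k\in\R^d$ define
\begin{equation}\label{A}
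(A(k)\psi)(n):=a_n\psi(n)+\sum_mV_{n-m}\psi(m),\qquad a_n:=\|k+n\omega\|^2-E .
\end{equation}
The convolution part is denoted by $V$. Replacing $k$ by $k+n\omega$ amounts to shifting the lattice by $n$. The definitions below make sense for any complex diagonal $a_n$. For a finite set $\Lambda$, let $A_\Lambda:\ell^2(\Lambda)\to\ell^2(\Z^l)$ be the restriction of $A$, and put
\[
\nu(\Lambda):=\min_{\|\psi\|=1}\|A_\Lambda\psi\| .
\]
This number decreases as $\Lambda$ grows.

\begin{defn}
A site $n$ is $(L,\gamma)$-regular if every bounded $\psi$ satisfies
\begin{equation}\label{reg}
|\psi(n)|\le\frac12\sup_me^{-\gamma|m-n|}|\psi(m)|+e^L\max_{|m-n|\le L}|(A\psi)(m)| .
\end{equation}
It is $L$-regular if this holds with $\gamma=\alpha/4$. A point $k$ is regular if the site $0$ is regular for $A(k)$.
\end{defn}

Regularity persists when $L$ increases or $\gamma$ decreases, and it is a closed condition on $k$. A site with $|a_n|\ge K_1$ is $(0,\alpha)$-regular. Applying \eqref{reg} at a maximum of $|\psi|$, we get
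\begin{equation}\label{nu}
\nu(\Lambda)\ge\tfrac12e^{-L}(\#\Lambda)^{-1/2}\quad\text{if all sites of $\Lambda$ are $L$-regular.}
\end{equation}

\begin{lem}\label{decay}
Suppose that all sites within distance $w$ of $u$ are $L$-regular, and put $\delta:=\frac14e^{-2L}$.

(i) If $|\psi|\le1$ and $|(A\psi)(m)|\le\delta|\psi(m)|$ for $|m-u|\le w+L$, then $|\psi(u)|\le e^{-\alpha w/4}$.

(ii) If $A$ is self-adjoint, then $\|\one_{[-\delta,\delta]}(A)\be_u\|\le e^{-\alpha w/4}$.
\end{lem}

\begin{proof}
Put $g(n):=|\psi(n)|$ in case (i) and $g(n):=\|\one_{[-\delta,\delta]}(A)\be_n\|$ in case (ii). In case (ii), vectors $\psi$ in the unit ball of the spectral subspace satisfy $|\psi|\le g$ and $|A\psi|\le\delta g$, and $g$ is the supremum of such $|\psi|$. In both cases \eqref{reg} gives
\[
g(n)\le\tfrac34\sup_me^{-\alpha|m-n|/4}g(m),\qquad|n-u|\le w .
\]
Hence a positive maximum of $g(n)e^{-\alpha|n-u|/4}$ can only be attained where $|n-u|>w$.
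\end{proof}

A set has degree at most $B\ge2$ if it is a Boolean combination of sign conditions on real polynomials whose degrees sum to at most $B$. A subset of $\R^d$ is \emph{$(B,\eta)$-thin} if it has degree at most $B$ and meets every line in a set of length at most $\eta$. The set $\{k:\nu(\Lambda)<\delta\}$ has degree at most $C(\#\Lambda)^2$. Indeed, it is described by the signs of the coefficients of the characteristic polynomial of $A_\Lambda^*A_\Lambda-\delta^2$.

\section{Diophantine conditions and lattice points in thin sets}\label{s3}

The aim of this section is Proposition \ref{count}, which replaces the excision of frequencies.

Any $m\le d$ independent vectors $n_i\in\Omega(R)$ can be completed to $d$ independent vectors by coordinate vectors. So \eqref{SDC} gives
\begin{equation}\label{sv}
\Bigl\|\sum_{i=1}^mx_in_i\omega\Bigr\|\ge R^{-C}\max_i|x_i|,\qquad x\in\R^m .
\end{equation}

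\begin{prop}\label{count}
There are $\sigma,\varepsilon_0\in(0,1/10)$ and $C_*$ with the following property for all large $R$. If $S\subset\{\|k\|\le R^{\varepsilon_0}\}$ is $(R^{\varepsilon_0},R^{-C_*})$-thin, then for every $k\in\R^d$ the set
\[
X:=\{n\in\Omega(R):k+n\omega\in S\}
\]
has at most $R^{1-\sigma}$ elements.
\end{prop}

In the next three lemmas $Y\subset\C^l$ is an irreducible variety of dimension $m\ge2$ and degree at most $D$, and the constants may depend on $D$ and $\varepsilon$. We call $Y$ a \emph{cylinder} if it is invariant under translations along some line. The first lemma is a standard device, see \cite{HB}.

\begin{lem}\label{height}
There is $D'=D'(D,l)$ such that for any $X'\subset Y\cap\Omega(R)$ one of the following holds.

(a) $X'$ lies on a hypersurface of degree at most $D'$ not containing $Y$.

(b) Every polynomial of degree at most $D'$ vanishing on $X'$ vanishes on $Y$. The ideal of $Y$ is generated by such polynomials $f_i$ with integer coefficients bounded by $R^C$.
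\end{lem}

\begin{proof}
The ideal of $Y$ is generated in degrees at most some $D'(D,l)$. If (a) fails, its elements of degree at most $D'$ are exactly the polynomials vanishing on $X'$. They solve a linear system with integer coefficients bounded by $R^{D'}$, and Cramer's rule gives the required basis.
\end{proof}

\begin{lem}\label{reduce}
Let $\varepsilon>0$. Suppose that $m\ge d$ or that $Y$ is a cylinder. If $S$ is $(B,\eta)$-thin with $\eta\le R^{-C}$, then $X\cap Y$ is covered by $B^CR^\varepsilon$ hypersurfaces of degree at most $C$, none of which contains $Y$.
\end{lem}

\begin{proof}
We may assume that $X\cap Y$ is in case (b) of Lemma \ref{height}. Put $\pi(x):=k+x\omega$. We first find a set $Z\subset\R^l$ of dimension at most $m-1$ and degree at most $B^C$ such that, outside one admissible hypersurface, every $n\in X\cap Y$ is within $R^C\eta$ of $Z$.

Let $m\ge d$. After relabelling, some maximal minor of the Jacobian of $f_1,\dots,f_{l-m}$ does not vanish identically on $Y$. Discard the hypersurface where it vanishes. (If $m=l$, there are no $f_i$ and nothing is discarded.) At a remaining point $n$ the minor is a non-zero integer. The kernel of the Jacobian then contains $d$ independent integer vectors of size at most $R^C$. By \eqref{sv}, the differential at $n$ of
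\[
\Phi:=(f_1,\dots,f_{l-m},\pi)
\]
has a right inverse of norm at most $R^C$. The second derivatives of $\Phi$ near $n$ are also at most $R^C$. Hence $\Phi$ is a submersion on a ball of radius $R^C\eta$ about $n$, and the image of this ball contains the $2\eta$-ball about $\Phi(n)=(0,\pi(n))$.

Let $F$ be the product of the non-zero polynomials defining $S$. The $2\eta$-ball about $\pi(n)\in S$ is not contained in $S$, so it contains a zero of $F$. We can therefore take for $Z$ the set of regular points of $\Phi$ that are mapped into $\{0\}\times\{F=0\}$.

Now let $Y$ be a cylinder. A direction $v$ is invariant if and only if all $\partial_vf_i$ vanish on $Y$, or equivalently on $X\cap Y$. This is a linear system with integer coefficients bounded by $R^C$. So there is an invariant $v\in\Z^l\setminus\{0\}$ with $|v|\le R^C$, and then $\|v\omega\|\ge R^{-C}$. Let $Z$ consist of those $x\in Y\cap\R^l$ for which $0$ is a boundary point of $\{t:\pi(x+tv)\in S\}$. This set meets every line parallel to $v$ in finitely many points, so $\dim Z\le m-1$. By thinness, each $n\in X\cap Y$ is within $R^C\eta$ of $Z$.

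We now use the determinant method \cite{BP,PW}. Choose $m$ coordinates that are algebraically independent on $Y$, and consider the $p\asymp g^m$ monomials of degree at most $g$ in them. Let $r$ be large in terms of $g$. By Appendix 1, $Z\cap[-2R,2R]^l$ is covered by $B^C$ images of maps $\phi:(0,1)^{m-1}\to\R^l$ with $C^r$-norm at most $CR$. Cut the domain of each $\phi$ into cubes of side about $\delta:=R^{-\varepsilon/l}$.

Take $p$ points of $X$ within $R^C\eta$ of the image of one cube, and form the determinant of the values of our monomials at these points. It is an integer. Move the points onto the image and expand by Taylor's formula. This bounds the determinant by
\[
CR^{gp}\delta^{s}+R^{gp+C}\eta,
\]
where $s\ge cp^{m/(m-1)}$ is the sum of the degrees of the $p$ lowest monomials in $m-1$ variables. Since $s/(gp)\to\infty$ as $g\to\infty$, the bound is less than $1$ for a suitable $g$ and $\eta\le R^{-C}$. Thus all these determinants vanish. The points attached to one cube therefore lie on a hypersurface of degree at most $g$ in the chosen coordinates, and it cannot contain $Y$.
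\end{proof}

\begin{lem}\label{growth}
If $Y$ is not a cylinder, then $\#(Y\cap\Omega(T))\le CT^{m-2+2/\sqrt3+\varepsilon}$.
\end{lem}

\begin{proof}
A variety of dimension $j$ and bounded degree has $O(T^j)$ points in $\Omega(T)$. So by Lemma \ref{height} we may assume that $Y$ is defined over $\Q$.

For degree at least $3$ we use Vermeulen's theorem \cite{V}, which builds on \cite{Sal}. It concerns an irreducible variety over $\Q$ that is not the preimage of a curve under a linear map $\mathbb A^l\to\mathbb A^{l-m+1}$. Such a variety has $O(T^{m-1+\varepsilon})$ points in $\Omega(T)$ if its degree is at least $4$, and $O(T^{m-2+2/\sqrt3+\varepsilon})$ if its degree is $3$. The constants depend only on $l$, $\varepsilon$ and the degree.

A variety of degree $1$ is a cylinder. One of degree $2$ is identified by a coordinate projection with a quadric in $\C^{m+1}$. By Lemma \ref{height} we may assume that the quadric has integer coefficients bounded by $T^C$. Its quadratic part has rank at least $2$, since $Y$ is not a cylinder. After a bounded change of variables, this part is non-degenerate in the first two variables. Completing squares, we get an equation $x^2-\Delta y^2=P(z)$ with $\Delta\ne0$ and $z\in\Z^{m-1}$. Here $P\not\equiv0$ by irreducibility. Each $z$ with $P(z)\ne0$ gives $O(T^\varepsilon)$ points by the divisor bound. The $O(T^{m-2})$ other values of $z$ give $O(T)$ points each.
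\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Start with $Y=\C^l$ and apply Lemma \ref{reduce} repeatedly to the irreducible components that arise, with $B=R^{\varepsilon_0}$. After at most $l$ rounds, $X$ is covered by $B^CR^{l\varepsilon}$ irreducible varieties of bounded degree. Each is a point, a curve, or a non-cylinder of dimension at most $d-1$.

Consider the norm $\|x\|_*:=\max(|x|/R,\|x\omega\|/R^{\varepsilon_0})$ on $\R^l$. The diameter of $X$ in this norm is at most $2$. By \eqref{DC}, every non-zero integer vector has norm at least $c/T$, where
\[
T:=R^{(\tau+\varepsilon_0)/(1+\tau)} .
\]
A reduced basis $v_i$ of $\Z^l$ satisfies $\|\sum x_iv_i\|_*\ge c\max_i|x_i|\,\|v_i\|_*$. In this basis, $X$ lies in a cube of size $CT$. Changing the basis preserves degrees and cylinders, so Lemma \ref{growth} gives
\[
\#X\le CB^CR^{l\varepsilon}T^{\beta+\varepsilon},\qquad\beta:=\max(1,\,d-3+2/\sqrt3).
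\]
Condition \eqref{DC} says that $\beta\tau<1+\tau$. It remains to choose first $\varepsilon$ and then $\varepsilon_0$ small.
\end{proof}

\section{Step zero}\label{s4}

In this section $E=\rho^2$ with $\rho$ large. We prove the resolvent estimate at scales up to a small power of $\rho$. No smallness of $V$ is needed.

\subsection{Resonant sites}
The following argument is adapted from the analysis of clusters in \cite[Section 5]{KPS}.

\begin{lem}\label{geom}
For each integer $K\ge2$ there is $C_1=C_1(K)$ with the following property. Let $Q\ge C_1$, $\|\kappa\|\ge Q^{C_1}$ and $b_n:=\|\kappa+n\omega\|^2-E'$, where $|b_0|\le K_1$. Then there is an integer $q\in[Q,Q^{C_1}]$ such that
\[
|b_n|\ge|n|^{3/2}\quad\text{whenever}\quad q\le|n|\le2q^K .
\]
\end{lem}

\begin{proof}
Put $R_0:=\lceil Q\rceil$ and $R_{i+1}:=2R_i^{C'K}$, with $C'$ a large integer. Let $\mathcal V_i\subset\R^l$ be the span of the sites $n\in\Omega(R_i)$ with $|b_n|\le R_i^2$. These sites satisfy $|\langle\kappa,n\omega\rangle|\le CR_i^2$. By \eqref{sv}, the projection of $\kappa$ onto $\mathcal V_i\omega$ has norm at most $R_i^C$. Since $\kappa$ is large, $\dim\mathcal V_i<d$ for $i\le d$. Hence $\mathcal V_i=\mathcal V_{i+1}$ for some $i<d$.

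Take $q:=R_i^{C'}$ and let $q\le|n|\le R_{i+1}$. If $n\notin\mathcal V_i$, then $|b_n|>R_{i+1}^2$. If $n\in\mathcal V_i$, then $\|n\omega\|\ge R_i^{-C}|n|$ by \eqref{sv}, and
\[
b_n\ge\|n\omega\|^2-R_i^C\|n\omega\|-K_1\ge|n|^{3/2}.\qedhere
\]
\end{proof}

\subsection{Estimates on lines}
Put $K:=100l^2$, $C_1:=C_1(K)$ and $C_2:=2KC_1$. Call an operator of the form \eqref{A} \emph{$Q$-good} if either $|a_0|\ge K_1$, or for some integer $q\in[Q,Q^{C_1}]$ and $R:=q^K$ we have
\begin{equation}\label{good}
|a_n|\ge K_1\ \text{ for }\sqrt R\le|n|\le R,\qquad\nu(\Omega(2R))\ge e^{-\sqrt R}.
\end{equation}
By Lemma \ref{annulus}, the site $0$ is then $(Q^{C_2},\alpha/2-C/Q)$-regular.

Fix a line $k+t\xi$ with $\|\xi\|=1$. Let $A(t)$, $t\in\C$, be the analytic continuation of $A(k+t\xi)$. Lines nearly tangent to the sphere $\|k\|=\rho$ will be reached from the complex domain, in the spirit of \cite{Th}.

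\begin{lem}\label{zero}
Let $(\log\rho)^2\le Q\le\rho^{1/(2C_2)}$. Suppose that either

(a) $Q^{C_2}\le y\le\rho$, or

(b) $y=0$ and $Q\ge(\log\rho)^{2C_2}$.

\noindent Then the set of $x\in\R$ for which $A(x+iy)$ is not $Q$-good has measure at most $C\rho e^{-Q}$.
\end{lem}

\begin{proof}
Let $t_*=x+iy$ be a point with $|a_0(t_*)|<K_1$. Such points lie in an interval of length $C\rho$. We find an interval centred at $t_*$, of length at most $2\rho$, in which the points that are not good have relative measure at most $Ce^{-Q}$. A subcover with overlap at most two then proves the lemma.

We have $\Re a_n(t_*)=\|k+x\xi+n\omega\|^2-E-y^2$. Let $q$ be given by Lemma \ref{geom} for these numbers, and put $R:=q^K$ and $\zeta:=t_*+\langle k,\xi\rangle$. Then
\begin{equation}\label{var}
a_n(t_*+\delta)-a_n(t_*)=2(\zeta+\langle n\omega,\xi\rangle)\delta+\delta^2 .
\end{equation}
Put $r:=q^{2l}$ if $|\zeta|\ge q^{10l}$, and $r:=q^{10l}$ otherwise. Put $t_0:=r^2/(r+|\zeta|)$ and $X:=\Omega(r^3)$.

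For $|\delta|\le4t_0$, the quantity \eqref{var} is at most $24r^2+Cr|n|$ in modulus. Hence $|a_n|\ge K_1$ on this whole disc for all $n\in\Omega(2R)\setminus X$. This gives the first half of \eqref{good}. Inverting the square block on $\Omega(2R)\setminus X$ also gives a holomorphic left inverse of $A_{\Omega(2R)\setminus X}$, of norm at most $1$.

Suppose that $\nu(\Omega(2R))\ge e^{-2Q}$ at some $t_1$ with $|t_1-t_*|\le t_0$. Lemma \ref{cartan}, with $s=2Q$ and $h=Q$, then gives the second half of \eqref{good} outside relative measure $Ce^{-Q}$, because $C\#X\,Q^2\le\sqrt R$. It remains to find $t_1$.

Let $|\zeta|\ge q^{10l}=r^5$; this is always so in case (a). Take $\delta:=i\beta/(2\zeta)$ with $0\le\beta\le r$. For $n\in X$, the quantity \eqref{var} equals $i\beta+O(1/r)$. So the sites with $|n|\ge q$ keep $|a_n|\ge K_1$. Each of the $O(q^l)$ other sites has $|a_n|<K_1$ only for $\beta$ in an interval of bounded length. For a suitable $\beta$, all $|a_n|$ on $\Omega(2R)$ are therefore at least $K_1$, and $\nu(\Omega(2R))\ge1$. This settles case (a).

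Finally, let $y=0$ and $|\zeta|<q^{10l}=r$, so that $t_0\ge r/2$. Apply case (a) with $Q':=Q^{1/C_2}$ on the line $\Im t=r/4$, to each of the points $k+n\omega$, $n\in\Omega(2R)$. The exceptional sets have total measure at most $\rho^Ce^{-Q'}<1$. So there is $t_1$ with $|t_1-t_*|\le t_0$ at which all sites of $\Omega(2R)$ are $Q$-regular. Now use \eqref{nu}.
\end{proof}

\section{Induction}\label{s5}

We now extend the estimate to all scales, for every energy in question.

\begin{thm}\label{ind}
There are $c_0,C_0,\rho_*,\varepsilon_*>0$ with the following property. Assume that either

(A) $E=\rho^2$ with $\rho\ge\rho_*$, or

(B) $|E|\le\rho_*^2$ and $\|V\|_\alpha\le\varepsilon_*$; in this case put $\rho:=\rho_*$.

\noindent Then for every $L\ge L_*:=\exp\sqrt{\log\rho}$ there is an $(L^{C_0},e^{-L^{c_0}})$-thin set $S_L=S_L(E)\subset\{k:|a_0|<K_1\}$ such that every $k\notin S_L$ is $(L,\gamma_L)$-regular, where $\gamma_L:=\frac\alpha4(1+1/\log L)$.
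\end{thm}

\begin{proof}
The constants are chosen in the order $C_0,c_0,\rho_*,\varepsilon_*$. All the sets below lie in $\{\|k\|\le2\rho\}$. Put $C_3:=4/(\sigma\varepsilon_0)$.

\emph{Base: $L\le\rho^{C_3}$.} In case (A), let $S_L$ be the set where $A(k)$ is not $Q$-good, with $Q:=\min(L,\rho)^{1/(2C_2)}$. Its degree is at most $Q^C$. By Lemma \ref{zero}, it is as required if $c_0<1/(2C_2C_3)$. In case (B), take $S_L:=\{|a_0|<e^{-L}\}$. It meets lines in length at most $Ce^{-L/2}$, and \eqref{reg} holds outside it if $\varepsilon_*\le\frac12\exp(-\rho_*^{C_3})$.

\emph{Step: $L>\rho^{C_3}$.} Put $L'':=L^{\sigma^2/32}$ and $L':=(L'')^{c_0/2}$. Both exceed $L_*$ if $\rho_*$ is large, so we may assume the theorem at these scales. If $c_0$ is small, Proposition \ref{count} applies to $S_{L'}$ at every scale $R\in[L^{\sigma/2},L]$. For such $R$ put
\[
T_R:=\{k:\nu(\Omega(R))<\exp(-R^{1-\sigma/2})\}.
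\]
We claim that $T_R$ meets every line in length at most $CL\exp(-R^{\sigma/4})$.

Only the part of the line with $\|k\|\le CL$ matters. Cut it into intervals of half-length $t_0:=e^{-3L'}$. Let $k_*$ be the centre of one of them, and put $X:=\{n\in\Omega(R):k_*+n\omega\in S_{L'}\}$. Then $\#X\le R^{1-\sigma}$. By \eqref{nu}, $A_{\Omega(R)\setminus X}(k_*)$ has a left inverse $\mathcal B$ of norm at most $e^{2L'}$. So $(\mathcal BA_{\Omega(R)\setminus X}(t))^{-1}\mathcal B$ is a holomorphic left inverse in the disc of radius $4t_0$, of norm at most $2e^{2L'}$.

The points $k$ of the line with $k+n\omega\in S_{L''}$ for some $n\in\Omega(R)$ have measure at most $L^Ce^{-(L')^2}<t_0$. So by \eqref{nu} our interval contains a point where $\nu(\Omega(R))\ge e^{-2L''}$. Lemma \ref{cartan}, with $s=2L''\le2R^{\sigma/16}$ and $h=R^{\sigma/4}$, proves the claim.

Next we turn these norm bounds into regularity, as in \cite{BGS}. Fix an integer $J\ge4/\sigma^2$ and put
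\[
\delta:=(1-\sigma/2)/J,\qquad R_j:=L^{\sigma/2+j\delta},\qquad m:=\lceil L^{\delta(1-\sigma/2)}\rceil .
\]
Then $R_J=L$ and $m^J>L^{1-\sigma}$. Define
\[
S_L:=\{|a_0|<K_1\}\cap\bigcup_{j=1}^J\ \bigcup_{n\in\Omega(L)}(T_{R_j}-n\omega).
\]
This set has degree at most $L^{3l+1}$, and it is thin as required if $c_0<\sigma^2/8$.

Let $k\notin S_L$. We may assume $|a_0|<K_1$. Put $X:=\{n\in\Omega(L):k+n\omega\in S_{L'}\}$. We prove the following by induction on $j$:
\begin{quote}
if $n+\Omega(R_j)\subset\Omega(L)$ contains fewer than $m^j$ points of $X$, then $n$ is $(R_j,\gamma_{L'}-CjL^{-\delta\sigma/2})$-regular.
\end{quote}
For $j=0$ this holds because $n\notin X$. Suppose that $n$ satisfies the hypothesis for $j+1$. Consider the sites $u\in n+\Omega(R_{j+1}/3)$ that violate the hypothesis for $j$. Fewer than $m$ of the cubes $u+\Omega(R_j)$ can be disjoint. So the numbers $|u-n|$ lie in $m$ intervals of length $4R_j$. Moreover, $R_{j+1}^{1-\sigma/2}\le4R_j$, since $\delta\le\sigma^2/4$. Lemma \ref{annulus} at $n$, with $R=R_{j+1}/3$ and $s=4R_j$, gives the statement for $j+1$.

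Since $\#X\le L^{1-\sigma}<m^J$, the statement applies to $n=0$ and $j=J$. Finally, $\gamma_{L'}-CJL^{-\delta\sigma/2}\ge\gamma_L$ for large $L$.
\end{proof}

\section{Proof of the main results: absolute continuity}\label{s6}

Let $\mathcal I$ be a compact interval in the interior of a compact interval $\mathcal I'$ of energies covered by Theorem \ref{ind}. We show that $H_\theta$ is purely absolutely continuous inside $\mathcal I$. This proves the second assertion of Theorem \ref{main}. It also proves Theorem \ref{small}, on taking $K_0=1$.

Fix $f$ with $\hat f\in C_0^\infty(\R^d)$, and put $M(z):=\langle(H_\theta-z)^{-1}f,f\rangle$. Constants may now depend on $f$ and the two intervals. For a large integer $L$ put $\epsilon:=e^{-4L}$ and $\epsilon':=e^{-4(L+1)}$. We prove that
\begin{equation}\label{cauchy}
\int_{\mathcal I}|M(E+i\epsilon)-M(E+i\epsilon')|\,dE\le L^Ce^{-L^{c_0}} .
\end{equation}
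The right-hand side is summable in $L$. So the densities $\pi^{-1}\Im M(\cdot+ie^{-4L})$ converge in $L^1(\mathcal I)$. They also converge weakly to the spectral measure of $f$, which is therefore absolutely continuous inside $\mathcal I$. Such $f$ are dense, so \eqref{cauchy} suffices.

\subsection{Reduction to matrices}
Put $N:=L^{C}$ with $C$ large. Let $H_N(k)$ be the square block of $A(k)+E$ on $\Omega(N)$. For $E\in\mathcal I$ and $z=E+iy$ with $y\in\{\epsilon,\epsilon'\}$, put $\psi_k:=(H_N(k)-z)^{-1}\be_0$. Then $\|\psi_k\|\le C/\epsilon$.

Apply Proposition \ref{count} to $S_L(E)$ at the scale $N$. It gives $r\in[N/4,N/2]$ such that all sites with $||n|-r|\le2L^2$ are $L$-regular. By Lemma \ref{decay}(i), $|\psi_k(n)|\le e^{-cL^2}$ for $||n|-r|\le L^2$. Since
\[
(H_N(k)-z)(1-\one_{\Omega(r)})\psi_k=-\one_{\Omega(N)}[V,\one_{\Omega(r)}]\psi_k ,
\]
we get $\|(1-\one_{\Omega(r)})\psi_k\|\le e^{-cL^2}$. Hence, uniformly in $k$,
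\[
(A(k)-iy)\psi_k=\be_0+\mathcal R_k,\qquad|\mathcal R_k(n)|\le e^{-cL^2}e^{-c|n|}.
\]
Define $u$ by
\[
\hat u(k):=\sum_{n\in\Omega(N)}e^{i\langle n,\theta\rangle}\psi_{k-n\omega}(n)\hat f(k-n\omega).
\]
The Fourier transform of $(H_\theta-z)u-f$ is given by the same expression, summed over all $n$, with $\mathcal R$ in place of $\psi$. So $\|u-(H_\theta-z)^{-1}f\|\le\epsilon$. Up to an error $O(\epsilon)$, the difference in \eqref{cauchy} is therefore
\begin{equation}\label{fin}
\sum_{n\in\Omega(N)}e^{i\langle n,\theta\rangle}\int\hat f(k)\overline{\hat f(k+n\omega)}\,\langle\varphi(H_N(k)-E)\be_0,\be_n\rangle\,dk ,
\end{equation}
where $\varphi(x):=(x-i\epsilon)^{-1}-(x-i\epsilon')^{-1}$. Note that $\int\varphi=0$ and $|\varphi(x)|\le C\epsilon/(x^2+\epsilon^2)$.

\subsection{Integration along lines}
Fix $n$, write $k=(t,k')$, and fix $k'$. Let $F(t,\lambda)$ be the square-free part of the characteristic polynomial of $H_N$. Away from the zeros of its discriminant, the distinct eigenvalues $\lambda(t)$ and their projections $\Pi(t)$ are analytic. We have $\lambda'=-F_t/F_\lambda$, and $\Pi$ is the value at $z=H_N$ of the polynomial
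\[
\frac{F(t,z)-F(t,\lambda)}{(z-\lambda)F_\lambda(t,\lambda)} .
\]
So $\lambda'$ and $\Pi$ are rational functions of $(t,\lambda)$, of degree at most $N^C$.

Put $v:=e^{-3L}$. By B\'ezout's theorem, the eigenvalue branches over the support of $\hat f$ split into $N^C$ arcs with two properties. On each arc, $\lambda'$ and the real and imaginary parts of $\langle\Pi\be_0,\be_n\rangle$ are monotone. Also, either $|\lambda'|\ge v$ or $|\lambda'|\le v$ on the whole arc. We estimate the $L^1(\mathcal I)$-norm of the contribution of one arc to the $t$-integral in \eqref{fin}.

If $|\lambda'|\ge v$, take $\lambda$ as the variable. The contribution is $\int h(\lambda)\varphi(\lambda-E)\,d\lambda$, where $\|h\|_{L^1}\le C$ and $h$ has total variation at most $C/v$. Thus $\|h(\cdot+x)-h\|_{L^1}\le C(|x|/v)^{1/2}$. Since $\int\varphi=0$, the norm in question is at most $C(\epsilon/v)^{1/2}=Ce^{-L/2}$.

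If $|\lambda'|\le v$, then $\lambda$ stays within $Cv\le\frac14e^{-2L}$ of a number $E'$. If $E'\notin\mathcal I'$, the contribution is $O(\epsilon)$. Otherwise we use $S_L(E')$. Outside a set of $t$ of measure $L^Ce^{-L^{c_0}}$, all sites of $\Omega(L)$ are $L$-regular at the energy $E'$. For such $t$, Lemma \ref{decay}(i) applies to unit vectors in the range of $\Pi$ and gives $\|\Pi\be_0\|\le e^{-\alpha L/4}$. As $\|\varphi\|_{L^1}\le C$, the contribution is at most $L^Ce^{-L^{c_0}}$.

Summing over the arcs and over $n$, and integrating over a bounded set of $k'$, we obtain \eqref{cauchy}.\qed

\section{Proof of the main results: the semi-axis}\label{s7}

It remains to show that $E=\rho^2$ is in the spectrum when $\rho$ is large. We define numbers $I_j$, which measure the convex part of the Fermi surface minus its concave part at the $j$-th scale. We show that $I_j$ stays close to $I_1$, that $I_1$ is large, and that $I_j\to0$ in a gap.

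\subsection{The momentum distribution}
Put $f_\epsilon(x):=\pi^{-1}\arctan(x/\epsilon)$ and
\[
\nn_\epsilon(k):=\langle f_\epsilon(A(k))\be_0,\be_0\rangle\in[-\tfrac12,\tfrac12].
\]
Let $G:=(A(k)-iy)^{-1}$, and let $p:=\partial A/\partial k_1$, a diagonal operator with entries $p_n$. Since $f_\epsilon(x)=\pi^{-1}\int_\epsilon^\infty\Re(x-iy)^{-1}dy$, we have
\begin{equation}\label{dn}
\partial_1\nn_\epsilon(k+n\omega)=-\frac1\pi\int_\epsilon^\infty\Re\langle GpG\be_n,\be_n\rangle\,dy .
\end{equation}
The inequality $\|p\psi\|^2\le4\langle A\psi,\psi\rangle+C\rho^2\|\psi\|^2$ gives
\begin{equation}\label{pG}
\|pG\be_n\|\le C\rho\bigl(\|G\be_n\|+\|G\be_n\|^{1/2}\bigr),
\end{equation}
and the same holds for $G^*$. In particular, the part $y\ge1$ of \eqref{dn} converges and is $O(\rho)$.

The next lemma says that, away from the Fermi surface, an isolated group of sites conserves its total occupation.

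\begin{lem}\label{conserve}
Let $L'\le L$, $\epsilon:=e^{-4L}$ and $w:=L^2/2$, and let $\CC\subset\Z^l$ be finite. Suppose that all sites within distance $w$ of $\CC$ are $L$-regular. Suppose also that all sites within distance $w$ of both $\CC$ and its complement are $L'$-regular. Then
\[
\Bigl|\sum_{n\in\CC}\partial_1\nn_\epsilon(k+n\omega)\Bigr|\le Ce^{6L'}\sum_{n\in\CC}(\rho+\|k+n\omega\|).
\]
\end{lem}

\begin{proof}
Only the range $\epsilon\le y\le1$ in \eqref{dn} has to be considered. From $[\one_\CC,G]=G[V,\one_\CC]G$ we get
\[
\Tr(\one_\CC GpG)=\sum_{n\in\CC}p_n\langle G^2\be_n,\be_n\rangle+\Tr([V,\one_\CC]GpG^2).
\]
In the sum, $\Re\langle G^2\be_n,\be_n\rangle=\partial_y\Im\langle G\be_n,\be_n\rangle$. The function $\Im\langle G\be_n,\be_n\rangle$ is at most $1$ at $y=1$. By Lemma \ref{decay}(ii), it is at most $16\epsilon e^{4L}+\epsilon^{-1}e^{-\alpha w/2}\le C$ at $y=\epsilon$. So the sum contributes at most $C\sum_{n\in\CC}|p_n|$.

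The last trace is bounded by
\[
\sum|V_{v-u}|\,\|G^2\be_v\|\,\|pG^*\be_u\|,
\]
summed over pairs with exactly one of $u,v$ in $\CC$. If $|u-v|\le w/2$, Lemma \ref{decay}(ii) applies at $u$ and $v$ with the scale $L'$ and the radius $w/2$. With \eqref{pG}, it bounds the product of the norms by $C\rho e^{6L'}$. The other pairs contribute at most $C\rho\,\#\CC\,e^{-\alpha w/2}\epsilon^{-3}\le C\rho\,\#\CC$.
\end{proof}

\subsection{Blocks}

\begin{lem}\label{chain}
There is $C_4$ such that the following holds for any fixed $P'$ and large $\rho$. Let $L\ge L_*$ and $L\le w\le L^{P'}$. Then any sequence of sites $n$ with $k+n\omega\in S_L$ and with steps at most $3w$ has diameter at most $w^{C_4}$.
\end{lem}

\begin{proof}
Shift the sequence so that it passes through $0$. If $(3w)^{C_1(2)}\le\rho/2$, use Lemma \ref{geom} with $K=2$ and $Q=3w$. It gives a layer $q\le|n|\le2q^2$ that the sequence cannot cross. Otherwise $\rho\le w^C$. Then Proposition \ref{count} applies with $R=w^{C}$, where $C$ is independent of $P'$ and $R^\sigma>3w$. A sequence leaving $\Omega(R)$ would have more than $R^{1-\sigma}$ sites in it.
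\end{proof}

Fix $P\ge\max(C_4+2,\,2/c_0)$ and put
\[
L_j:=L_*^{P^j},\qquad w_j:=L_{j+1}^2,\qquad\epsilon_j:=e^{-4L_{j+1}} .
\]
For a given $k$, call a site $n$ \emph{$j$-singular} if $k+n\omega\in S_{L_i}$ for all $0\le i\le j$. All other sites are $L_j$-regular.

For $j\ge1$, a \emph{$j$-block} is a connected component of the union of the cubes $n+\Omega(w_j)$ over the $(j-1)$-singular sites $n$. (Sites at distance $1$ are neighbours.) A $j$-block is \emph{active} if it contains a $j$-singular site. By Lemma \ref{chain}, $j$-blocks have diameter at most $w_j^{C_4+1}$. Put
\[
U_j:=\{k:\ 0\text{ belongs to an active $j$-block}\}.
\]
Membership in $U_j$ depends only on which sites of $\Omega(L_j^C)$ are singular. So $U_j$ is $(L_j^C,\,L_j^Ce^{-L_{j-1}^2})$-thin and lies in $\{\|k\|\le\rho+L_j^C\}$. We need two further properties.

(i) If $k\notin U_j$, then all sites of $\Omega(w_j)$ are $L_j$-regular. By closedness, this also holds on the closure of the complement of $U_j$.

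(ii) Let $k\in D_j:=U_j\setminus U_{j+1}$, and let $\CC(k)$ be the $j$-block containing $0$. Then $\CC(k)$ satisfies the hypotheses of Lemma \ref{conserve} with $L'=L_{j-1}$ and $L=L_{j+1}$. Moreover, for $n\in\CC(k)$ we have $k+n\omega\in D_j$ and $\CC(k+n\omega)=\CC(k)-n$.

Property (i) is clear from the definition. To see (ii), note that a $(j-1)$-singular site within $w_j/2$ of $\CC(k)$ lies in $\CC(k)$ together with its whole cube. Also, $\CC(k)$ contains a $j$-singular site. So its $w_j$-neighbourhood lies in one $(j+1)$-block, and this block is not active.

\subsection{The invariant}
Write $k=(k_1,k')$. Below, ``line'' means a line in the direction of $k_1$. On each line, $U_j$ consists of at most $L_j^C$ intervals. For $k\in U_j$, let $\phi(k')$ be the left endpoint of the interval containing $k$. For almost every $k'$ it is locally analytic in $k_2$. Put
\[
W_j(k):=\chi(\partial_2^2\phi),\qquad\chi(x):=\max(-1,\min(1,-\rho x)),
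\]
and define
\begin{equation}
I_j:=\int_{U_j}W_j\,\partial_1\nn_{\epsilon_j}\,dk .
\end{equation}
Since $W_j$ is constant on each interval, the integral over a line is a weighted sum of increments of $\nn_{\epsilon_j}$. Every increment is at most $1$ in modulus.

\begin{lem}\label{stable}
We have $|I_{j+1}-I_j|\le(\rho L_j)^Ce^{-L_{j-1}}$ for $j\ge1$.
\end{lem}

\begin{proof}
Call quantities of this size negligible, and put $g:=\partial_1\nn_{\epsilon_j}$. At the endpoints of the intervals of $U_{j+1}$, property (i) and Lemma \ref{decay}(ii) give $|\nn_{\epsilon_j}-\nn_{\epsilon_{j+1}}|\le Ce^{-2L_{j+1}}$. So, up to a negligible error,
\[
I_j-I_{j+1}=\int_{U_j\cap U_{j+1}}(W_j-W_{j+1})g-\int_{U_{j+1}\setminus U_j}W_{j+1}g+\int_{D_j}W_jg .
\]

Intersecting intervals of $U_j$ and $U_{j+1}$ have left endpoints within $L_j^Ce^{-L_{j-1}^2}$ of each other. Apply Lemma \ref{jet} in each $(k_1,k_2)$-plane, with $u=e^{-L_{j-1}}$. It shows that $W_j-W_{j+1}$ is negligible on $U_j\cap U_{j+1}$, except on a negligible set of lines. On each line this difference is bounded and piecewise constant, with at most $L_j^C$ pieces. So the first integral is negligible.

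On $U_{j+1}\setminus U_j$, property (i) and Lemma \ref{conserve} with $\CC=\{0\}$ and $L'=L_j$ give $|g|\le(\rho L_j)^Ce^{6L_j}$. The volume of $U_{j+1}$ is at most $(\rho L_j)^Ce^{-L_j^2}$. So the second integral is negligible.

For a function $F$ on $D_j$, put
\[
\bar F(k):=\frac1{\#\CC(k)}\sum_{n\in\CC(k)}F(k+n\omega).
\]
By (ii) and the translation invariance of Lebesgue measure, $\int_{D_j}\bar W_jg=\int_{D_j}W_j\bar g$. Hence
\[
\int_{D_j}W_jg=\int_{D_j}(W_j-\bar W_j)g+\int_{D_j}W_j\bar g .
\]
The first term on the right is negligible by the argument used for the first integral, applied to $U_j$ and its translates $U_j-n\omega$, $|n|\le L_j^C$. In the second term, (ii) and Lemma \ref{conserve} give $|\bar g|\le(\rho L_j)^Ce^{6L_{j-1}}$. The volume of $U_j$ is at most $(\rho L_j)^Ce^{-L_{j-1}^2}$, so this term is negligible too.
\end{proof}

\begin{lem}\label{first}
As $\rho\to\infty$, we have $I_1=(2+o(1))\operatorname{vol}\{k'\in\R^{d-1}:\|k'\|\le\rho\}$.
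\end{lem}

\begin{proof}
Put $\nn:=\nn_{\epsilon_1}$ and $N:=2w_1$. Every fixed power of $L_1$ is $\rho^{o(1)}$. Let $\Sigma:=\{k:|a_0|<\sqrt\rho\}$. Since $\|(A-a_0)\be_0\|\le K_0$, we have
\begin{equation}\label{out}
\nn=\tfrac12\operatorname{sgn}a_0+O(1/\rho)\quad\text{outside }\Sigma .
\end{equation}

Call a line exceptional in any of the following cases:
\begin{itemize}
\item $\|k'\|\ge\rho-\rho^{3/4}$;
\item it contains a point of $\Sigma$ where $|a_m|<2\sqrt\rho$ for some $m\in\Omega(N)\setminus\{0\}$;
\item it is excluded by Lemma \ref{jet}, applied to $U_1$ and the ball $\{\|k\|\le\rho\}$ with $\eta=2$ and $u=\rho^{2/3}$.
\end{itemize}
In the second case $|\langle k,m\omega\rangle|\le C\sqrt\rho$, so $k$ is within $\rho^{1/2+o(1)}$ of one of $\rho^{o(1)}$ equators of the sphere. Thus the exceptional lines meeting $U_1$ have measure at most $\rho^{d-5/4+o(1)}$. Each contributes at most $\rho^{o(1)}$, so we may ignore them.

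Fix a non-exceptional line. We claim that on it
\begin{equation}\label{half}
|\nn|=\tfrac12+O(\rho^{-1/2})\quad\text{on the closure of }\Sigma\setminus U_1 .
\end{equation}
Let $k\in\Sigma\setminus U_1$. The square block of $A(k)$ on $\Omega(N)$ has an eigenvalue $x$ with $|x-a_0|\le K_0$. We have $|a_m-x|\ge\sqrt\rho/2$ for $0<|m|\le N$. So a unit eigenvector $\psi$ can be chosen with $\|\psi-\be_0\|\le C\rho^{-1/2}$. For the same reason, $|\psi(m)|e^{\alpha|m|}$ attains its maximum at $0$, and hence $\|(A-x)\psi\|\le e^{-cN}$. By property (i) and Lemma \ref{decay}(i), $|x|>\frac14e^{-2L_1}$. Since $f_{\epsilon_1}$ has Lipschitz constant at most $1/\epsilon_1$, we obtain
\[
\nn=f_{\epsilon_1}(x)+O(\rho^{-1/2})=\tfrac12\operatorname{sgn}x+O(\rho^{-1/2}).
\]
This proves \eqref{half}. By continuity, the increment of $\nn$ over any interval of $\Sigma\setminus U_1$ is $O(\rho^{-1/2})$.

Our line meets $\Sigma$ in two intervals of length less than $1$, around the points $k_1=\pm\phi_0$, where $\phi_0:=(\rho^2-\|k'\|^2)^{1/2}$. By \eqref{out} and \eqref{half}, the increments of $\nn$ over the intervals of $U_1$ that meet the right one add up to $1+O(\rho^{-1/2+o(1)})$. For the left one they add up to $-1+O(\rho^{-1/2+o(1)})$. Every other interval of $U_1$ has increment $O(1/\rho)$.

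Finally, $\partial_2^2\phi_0\le-1/\rho$. So Lemma \ref{jet} gives $W_1=\pm1+O(\rho^{-1/3})$ on the intervals near $\pm\phi_0$. Each non-exceptional line therefore contributes $2+o(1)$, uniformly.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Since $L_0=\exp\sqrt{\log\rho}$, the bounds in Lemma \ref{stable} add up to $o(1)$ as $\rho\to\infty$. By Lemma \ref{first}, for large $\rho$ we have $I_j\ge1$ for all $j$.

Suppose that $E$ is at a distance $\delta>0$ from the spectrum of $H_\theta$. For finitely supported $\psi$, consider the function $\sum_n\psi(n)e^{i\langle n,\theta\rangle}e^{i\langle k+n\omega,x\rangle}$. The operator $H_\theta-E$ acts on its coefficients as $A(k)$. Cutting it off on large balls and taking mean values, we get $\|A(k)\psi\|\ge\delta\|\psi\|$ for every $k$. By \eqref{dn} and \eqref{pG}, $\partial_1\nn_\epsilon$ is then bounded uniformly in $k$ and $\epsilon$. Hence
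\[
|I_j|\le C(\rho,\delta)\operatorname{vol}U_j\to0,
\]
a contradiction.
\end{proof}

\section{Appendices}

\subsection{Appendix 1. Semi-algebraic sets}
We use two known facts, always in a bounded number of variables.

First, a set defined from sets of degree at most $B$ by a first-order formula of bounded length has degree at most $B^C$. It has a cylindrical decomposition into $B^C$ analytic cells of degree at most $B^C$ \cite{BPR}.

Second, a subset of the unit cube of dimension at most $j$ and degree at most $B$ is covered by $B^{C(r)}$ images of maps from $(0,1)^j$ with bounded $C^r$-norms. This is the Yomdin--Gromov lemma in the form \cite[Theorem 1]{BN}.

\begin{lem}\label{jet}
Let $U,\tilde U\subset\R^2$ be bounded sets of degree at most $B$, and let $\eta,u>0$. Let $\phi(k_2)$ and $\tilde\phi(k_2)$ denote endpoints of the components of their sections in the direction of $k_1$. Outside a set of $k_2$ of measure at most $B^Cu$, the inequality $|\phi-\tilde\phi|\le\eta$ implies $|\phi''-\tilde\phi''|\le4\eta/u^2$.
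\end{lem}

\begin{proof}
Split the $k_2$-axis into $B^C$ intervals on which the endpoints form a fixed list of analytic functions. We may arrange that for each difference $h=\phi-\tilde\phi$, the functions $h'$ and $h''$ are monotone, and $|h|\le\eta$ holds everywhere or nowhere on the interval. If it holds, then $|h'|\le2\eta/u$ at distance at least $u$ from the ends. Hence $|h''|\le4\eta/u^2$ at distance at least $2u$.
\end{proof}

\subsection{Appendix 2. A resolvent lemma}

\begin{lem}\label{annulus}
Let $\gamma\in[\alpha/4,\alpha/2]$, $m\ge1$, $s\ge\log R$ and $ms\le cR$. Suppose that $\nu(\Omega(2R))\ge e^{-s}$. Suppose also that every $n\in\Omega(R)$ is $(R,\gamma)$-regular unless $|n|\in\mathcal J$, where $\mathcal J$ is a union of $m$ intervals of length at most $s$. Then $0$ is $(3R,\gamma-Cms/R)$-regular.
\end{lem}

\begin{proof}
Put $w:=C's$ with $C'$ large. Define $\phi$ on $[0,\infty)$ by $\phi(0)=0$, with $\phi'=\gamma$ on $\mathcal J+[0,w]$ and $\phi'=-\gamma$ elsewhere. Then $\phi(r)\le h-\gamma r$ with $h\le Cms\le R/2$. For bounded $\psi$, let $M$ be the maximum of $|\psi(n)|e^{\phi(|n|)}$, attained at $n$, and let $F:=\max_{\Omega(2R)}|A\psi|$. Since $|\psi(0)|\le M$, it suffices to bound $M$.

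If $|n|>R$, then $M\le\frac12e^{-\gamma'|n|}|\psi(n)|$ with $\gamma':=\gamma-(h+1)/R$.

If $|n|\le R$ and $|n|\notin\mathcal J$, then \eqref{reg} gives $M\le\frac12M+e^{R+h}F$.

If $|n|\le R$ and $|n|\in\mathcal J$, put $r:=|n|+w\le2R$, so that $\phi(r)=\phi(|n|)+\gamma w$. We have $A\one_{\Omega(r)}\psi=\one_{\Omega(r)}A\psi+[V,\one_{\Omega(r)}]\psi$. If exactly one of $u,v$ is in $\Omega(r)$, then $|\psi(v)|\le Me^{-\phi(r)+\gamma|u-v|}$. Hence
\[
|\psi(n)|\le e^s\,\#\Omega(2R)\,\bigl(F+2K_0Me^{-\phi(r)}\bigr).
\]
For large $C'$ this again gives $M\le\frac12M+e^{R+h}F$.
\end{proof}

\subsection{Appendix 3. Cartan's lemma}
The scalar estimate \cite{L} is as follows. Let $f$ be holomorphic for $|t|\le4$, with $|f|\le e^N$ and $\max_{|t|\le1}|f|\ge e^{-N}$. Then for $h\ge1$ we have $|f|\ge e^{-CNh}$ in the unit disc, outside discs with total radius $Ce^{-h}$. The next lemma is a version of the matrix estimate of \cite{BGS} for rectangular matrices.

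\begin{lem}\label{cartan}
Let $X\subset\Lambda$ be finite sets and $s,h\ge1$. Suppose that in the disc $|t-t_*|\le4t_0$ the operator $A_\Lambda(t)$ is holomorphic, $A_{\Lambda\setminus X}(t)$ has a holomorphic left inverse $\mathcal B(t)$, and both have norm at most $e^s$. Suppose also that $\nu(\Lambda)\ge e^{-s}$ at some $t_1$ with $|t_1-t_*|\le t_0$. Then
\[
\nu(\Lambda)\ge\exp(-C(\#X+1)sh)
\]
on $t_*+[-t_0,t_0]$, outside a set of measure $Ct_0e^{-h}$.
\end{lem}

\begin{proof}
We may assume $X\ne\emptyset$. Put $\mathcal M:=(1-A_{\Lambda\setminus X}\mathcal B)A_X$. Its norm is at most $e^{4s}$. Let $\varsigma(t)$ be its least singular value. Since $\mathcal M\psi=A_\Lambda(\psi-\mathcal BA_X\psi)$, we have $\varsigma\ge\nu(\Lambda)$.

Conversely, write $\psi=\psi'+\psi_X$ with $\psi'$ supported in $\Lambda\setminus X$ and $\psi_X$ in $X$. Then
\[
\mathcal M\psi_X=(1-A_{\Lambda\setminus X}\mathcal B)A_\Lambda\psi,\qquad\psi'=\mathcal B(A_\Lambda\psi-A_X\psi_X).
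\]
So $\nu(\Lambda)\ge e^{-Cs}\min(1,\varsigma)$. The function $f(t):=\det(\mathcal M(t_1)^*\mathcal M(t))$ is holomorphic. It satisfies $|f(t_1)|\ge e^{-2s\#X}$ and $|f(t)|\le e^{8s\#X}\min(1,\varsigma(t))$. Now apply the scalar estimate.
\end{proof}

\end{document}
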